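\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{introthm}{Theorem}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\len}{\operatorname{len}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}

\numberwithin{equation}{section}

\begin{document}

\title[The birational geometry of wildly ramified orders]{The birational geometry of wildly ramified orders on surfaces}
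\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a central simple algebra over the function field of an excellent surface whose closed points have perfect residue fields. We make no assumption on the characteristic or on the degree of $D$. We prove resolution of singularities for $D$: after finitely many blowups, a matrix ring over $D$ contains a maximal order of global dimension two. For projective surfaces over an algebraically closed field, we construct terminal resolutions and prove a contraction theorem. We deduce that either $D$ has a unique minimal model or, apart from classes of bounded period, $D$ is a matrix ring over the function field of a noncommutative projective line.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In this paper a \emph{surface} is an integral, separated, regular, excellent scheme of dimension two whose closed points have codimension two and perfect residue fields. Smooth surfaces over perfect fields and regular arithmetic surfaces are examples. We fix a central simple algebra $D$ of degree $d$ over the function field of a surface $Z$. The maximal orders in $D$ are noncommutative surfaces finite over their centers. Our purpose is to resolve their singularities and to classify them birationally.

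The birational classification of noncommutative surfaces has two halves. For surfaces infinite over their centers, Artin's conjecture \cite{artin} predicts that the function field comes from one of Van den Bergh's noncommutative $\mathbb{P}^1$-bundles \cite{vdb}. The generic fiber of such a bundle is a noncommutative projective line $\mathbb{P}(V)$, and this led Nyman to study these lines over perfect fields \cite{nyman}. We do not prove Artin's conjecture. We treat the other half, which Chan and Ingalls settled in characteristic zero \cite{ci}. Their method uses the theory of log surfaces and the description of tame ramification by cyclic covers. Neither applies to wild ramification, and wild ramification is hard to avoid. The Weyl algebra in characteristic $p$ already defines an order on $\mathbb{P}^2$ whose ramification divisor is a line with coefficient $3-3/p$, so that the associated pair is not log canonical.

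Our first result is a noncommutative form of Lipman's resolution theorem \cite{lipman}. It holds in positive and in mixed characteristic (Theorem \ref{thm.resolution}).

\begin{introthm}
There exist a finite sequence of blowups of closed points $Z' \rightarrow Z$, an integer $N$, and a maximal order in $M_N(D)$ on $Z'$ whose stalk at every closed point has global dimension two.
\end{introthm}

For the remaining results, suppose that $Z$ is projective over an algebraically closed field $k$. Let $d^2\Delta$ be the discriminant divisor of a maximal order, and put $K_D=K_Z+\Delta$. If $\rho$ is the blowup of a point $z$, with exceptional curve $E$, then the corresponding divisor upstairs has the form $\rho^*K_D+a(z)E$. We call $Z$ a \emph{terminal model} of $D$ if $a(z)>0$ for all $z$. By Lemma \ref{lemma.monotone}, every exceptional divisor over $Z$ then has positive discrepancy, as required in \cite{ci}. We prove the following (Corollary \ref{cor.terminal}, Theorem \ref{thm.regular} and Proposition \ref{prop.castelnuovo}).

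\begin{introthm}
A finite sequence of point blowups turns $Z$ into a terminal model. On a terminal model, every maximal order in $D$ has global dimension two at every closed point. Furthermore, every curve $P$ on a terminal model with $K_D\cdot P<0$ and $P^2<0$ is a $(-1)$-curve, and contracting it gives a terminal model.
\end{introthm}

The plurigenera $h^0(Z,mK_D)$, for $m>0$ divisible by $d$, are the same on all terminal models. They govern the classification (Theorem \ref{thm.classify}).

\begin{introthm}
Suppose $D$ is a division algebra.
\begin{enumerate}
\item If some plurigenus is nonzero, then $D$ has a unique terminal model on which $K_D$ is nef, and every terminal model is an iterated blowup of it.
\item If all plurigenera vanish, then either $D$ is the function field of a noncommutative projective line over the function field of a curve, or $\mathbb{P}^2$ is a terminal model on which $-K_D$ is ample and all ramification indices are at most $41$. In the latter case the period of $D$ divides $\operatorname{lcm}(1,\ldots,41)$.
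\end{enumerate}
\end{introthm}

Here a noncommutative projective line is a space $\mathbb{P}(V)$, where $V$ is a bimodule of dimensions $(2,2)$ or $(1,4)$ over a pair of fields. We have not tried to optimize the constant $41$.

In the wild case it does not suffice to resolve the ramification curve. For example, let $p=\operatorname{char}k$ be odd, and let $D$ be generated over $k(x,t)$ by $u,v$ with $uv-vu=1$, $u^p=1/t$ and $v^p=x^2$. On the affine plane, $D$ ramifies only along the line $t=0$, yet $a(z)=2/p-1<0$ at the origin. We do not attempt to classify wild Brauer classes. Instead we attach to a point of a curve a nonnegative rational number, its \emph{defect}, which is the error term in an adjunction formula. Nonnegativity forces the resolution process to stop, and a small defect forces finite global dimension.

We now comment on earlier work. Canonical divisors and adjunction for tamely ramified orders are developed in \cite{adj}, \cite{ck} and \cite{ci}. Chan and Ingalls have extended their theory to arithmetic surfaces for classes of prime index greater than $5$ \cite{ciarith}, \cite{citerminal}. Rains constructs maximal orders, including wild ones, from noncommutative ruled surfaces and their blowups \cite{rains}. To our knowledge, the theorems above were not known for general wildly ramified classes. Their closest commutative relative is Kato's theorem that a wild character on a surface becomes clean after blowing up \cite{kato}. We borrow three devices: a Morita form of the canonical covers of \cite{rvdb}, the use of a formal arc to end a chain of blowups \cite{artinlipman}, and Langton's elementary transformations \cite{langton}. We do not treat imperfect residue fields, and for arithmetic surfaces we prove only the resolution theorem.

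\medskip
{\it Notation and conventions:} Modules are right modules, and reflexivity is always over the center. A \emph{curve} on a surface is a prime divisor $P$, and $\kappa(P)$ is its function field. We write $\len$ for length. For lattices $L,L'$ in the same space we put $[L':L]=\len(L'/L\cap L')-\len(L/L\cap L')$. An order is \emph{regular} at a closed point if its stalk there has global dimension two. Since Ext commutes with flat base change, regularity descends along flat local homomorphisms of two-dimensional regular local rings.

We call a surface \emph{geometric} if it is either projective over an algebraically closed field $k$, or an iterated point blowup of the spectrum of a complete regular local ring with algebraically closed residue field $k$. In the second case mixed characteristic is allowed, and $K_Z$ is the relative canonical divisor. A curve is \emph{proper} if it is proper over $k$.

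\section{Orders on surfaces}

\subsection{Principal orders}
Let $O$ be a discrete valuation ring with uniformizer $t$. An $O$-order $A$ in $D$ is \emph{principal} if its Jacobson radical has the form $J=\pi A=A\pi$. We recall the structure of these orders from \cite[Sections 13, 18 and 39]{reiner}. Write the completion of $D$ as a matrix ring over a division algebra $D_0$, and let $\overline{D}_0$ be the residue division ring of $D_0$. The completion of $A$ consists of those matrices over the valuation ring of $D_0$ whose reduction is block upper triangular, with $c$ diagonal blocks of a common size $r$. Thus $A/J\cong M_r(\overline{D}_0)^c$, and conjugation by $\pi$ permutes the factors cyclically. The maximal orders are the principal orders with $c=1$.

Let $A^{\#}$ be the dual of $A$ under the reduced trace. We have $tA=J^e$ and $A^{\#}=J^{-m}$ for some integers $e\geq 1$ and $m\geq 0$. If $e_0,m_0$ are these integers for a maximal order, then the matrix description gives $e=ce_0$ and $m=cm_0+c-1$. Therefore
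\begin{equation}\label{eqn.invariant}
\frac{m}{e}+\frac{1}{e}=\frac{m_0}{e_0}+\frac{1}{e_0}.
\end{equation}
Suppose $O\subset O'$ is an extension of discrete valuation rings with ramification index one and separable residue extension. Then $(A/J)\otimes O'$ is semisimple. Hence $A\otimes O'$ is principal, with the same $e$ and $m$.

\subsection{Normal orders}
An order $\cA$ on $Z$ is \emph{normal} if it is reflexive and is principal at the generic point of every curve $P$. It is then a vector bundle of rank $d^2$. Maximal orders are normal, and normality is preserved by regular base change between surfaces. A reflexive lattice is determined by its stalks at curves, and finitely many of these stalks may be changed at will. We put
$$
\Delta_P=m_P/e_P, \qquad \Delta=\sum_P\Delta_PP, \qquad K_{\cA}=K_Z+\Delta .
$$
Let $\cJ_P^n$ be the reflexive fractional ideal which equals $J^n$ at $P$ and $\cA$ at all other curves. At $P$, each quotient $J^n/J^{n+1}$ has length $d^2/e_P$. Since $\cA^{\#}$ is the dual bundle of $\cA$, we obtain
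\begin{equation}\label{eqn.chern}
2c_1(\cA)=-d^2\Delta, \qquad c_1(\cJ_P^n)=c_1(\cA)-\frac{nd^2}{e_P}P .
\end{equation}

\begin{lemma}\label{lemma.ef}
Let $P$ be a curve on a geometric surface. Then the division ring $\overline{D}_0$ at $P$ is a field. If $f=[\overline{D}_0:\kappa(P)]$, then $e=cf$ and $d=er$. In particular, $e=f$ when $\cA$ is maximal at $P$.
\end{lemma}

\begin{proof}
The field $\kappa(P)$ is either a function field in one variable over $k$, or a complete discretely valued field with residue field $k$. By the theorems of Tsen and Lang, $\overline{D}_0$ is commutative. The degree of imperfection of $\kappa(P)$ is at most one, so $\overline{D}_0/\kappa(P)$ is a simple extension. Let $d_0$ be the degree of $D_0$. A lift of a primitive element generates a subfield of degree at least $f$, and a prime element generates a subfield of degree at least $e_0$. Hence $f,e_0\leq d_0$. As $e_0f=d_0^2$, we have $e_0=f=d_0$. Finally, $d=crd_0$.
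\end{proof}

\subsection{The order $\cA^{\natural}$}
The ideals $\cJ_P$ need not be locally principal. To repair this, let $\cN$ be the direct sum of the reflexive hulls of all products $\prod_P\cJ_P^{n_P}$ with $0\leq n_P<e_P$. There are finitely many summands, say $N$. We put
$$
\cA^{\natural}=\sEnd_{\cA}(\cN)\subset M_N(D).
$$
At each curve, $\cA^{\natural}$ is isomorphic to $M_N(\cA)$. It is therefore normal, it has the same $e_P$ and $\Delta_P$ as $\cA$, and it is maximal if $\cA$ is. Up to passing to matrix rings, its stalk at a point $z$ depends only on $\cA_z$.

\begin{lemma}\label{lemma.natural}
For the order $\cA^{\natural}$, the ideals $\cJ_P$ and the dual $(\cA^{\natural})^{\#}$ are generated at each closed point by elements which normalize the order. Furthermore, $\cA^{\natural}$ is regular at all but finitely many closed points.
\end{lemma}

\begin{proof}
Locally, multiplying by $\cJ_P$ and taking reflexive hulls permutes the summands of $\cN$ up to isomorphism. An isomorphism $\pi:\cN\rightarrow(\cN\cJ_P)^{**}$ generates the corresponding ideal of $\cA^{\natural}$ on the right. This ideal is two-sided, so $\cA^{\natural}\pi\subset\pi\cA^{\natural}$. Comparing determinants gives equality. The dual is generated by a product of powers of such elements.

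The order is Azumaya, hence regular, outside finitely many curves. On such a curve $P$, the quotient $\cA^{\natural}/\cJ_P$ is an order in a semisimple algebra. It is therefore maximal, hence hereditary, at almost all closed points. At these points $\cA^{\natural}$ is regular by the change of rings theorem \cite[7.3.7]{mr}.
\end{proof}

\section{The adjunction formula}

In this section $\cA$ is a normal order on a geometric surface $Z$, and $P$ is a possibly singular curve. We let $e,c,f,r$ be the integers attached to $P$ in Lemma \ref{lemma.ef}.

\subsection{The defect}
Put $G_n=\cJ_P^n/\cJ_P^{n+1}$. This is a torsion-free $\cO_P$-module, with generic fiber $\Gamma_n=J^n/J^{n+1}$, and $G_nG_{n'}\subset G_{n+n'}$. We have $\Gamma_0=M_r(L)$, where $L$ is a product of $c$ fields of degree $f$ over $\kappa(P)$. Let $C$ be the normalization of $P$ in $L$. Conjugation by $\pi$ induces an automorphism $\sigma$ of $C$ over $P$ which permutes its components transitively. The left and right actions of $L$ on $\Gamma_n$ differ by $\sigma^n$, so we may put
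$$
H_n=\cO_CG_n=G_n\cO_C .
$$
The matrix trace $\tr:\Gamma_0\rightarrow L$ gives a perfect pairing $\Gamma_n\times\Gamma_{-n}\rightarrow L$. Let $H_{-n}^*\subset\Gamma_n$ be the $\cO_C$-lattice dual to $H_{-n}$. The product $H_nH_{-n}$ lies in the order $H_0$, whose elements have integral traces. Hence
$$
G_n\subset H_n\subset H_{-n}^* .
$$
For a closed point $z\in P$ we define
$$
\ell_n(z)=\len(H_{-n}^*/G_n)_z+\len(H_{-n}/G_{-n})_z, \qquad
\lambda_z(P)=\frac{1}{d^2}\sum_{n=0}^{e-1}\ell_n(z).
$$
We call $\lambda_z(P)$ the \emph{defect}. It is nonnegative, it vanishes for almost all $z$, and it is unchanged on passing to a matrix ring over $\cA$.

\begin{prop}\label{prop.adjunction}
Suppose $P$ is proper, and let $g$ be the genus of a component of $C$. Then
$$
\Bigl(K_{\cA}+\frac1eP\Bigr)\cdot P=\frac{2g-2}{f}+\sum_{z\in P}\lambda_z(P).
$$
\end{prop}

\begin{proof}
We compute $S=\sum_{n=0}^{e-1}(\chi(G_n)+\chi(G_{-n}))$ in two ways. First, $H_{-n}$ and $H_{-n}^*$ are dual bundles of rank $r^2$ on $C$, so their Euler characteristics add up to $2r^2c(1-g)$. Since $er^2c=d^2/f$,
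$$
S=d^2\Bigl(\frac{2-2g}{f}-\sum_z\lambda_z(P)\Bigr).
$$
Second, $G_0,\ldots,G_{e-1}$ are the factors of a filtration of $\cA|_P$, and $G_{1-e},\ldots,G_0$ are the factors of a filtration of $\cJ_P^{1-e}|_P$. By Riemann--Roch on $P$ and (\ref{eqn.chern}),
$$
S=d^2\Bigl(2\chi(\cO_P)-\Delta\cdot P+\bigl(1-\tfrac1e\bigr)P^2\Bigr).
$$
The result follows, since $2\chi(\cO_P)=-(K_Z+P)\cdot P$.
\end{proof}

\subsection{Behavior under blowing up}
Let $\rho:Z'\rightarrow Z$ be the blowup of $z$, with exceptional curve $E$. Let $\cA'$ be a normal order on $Z'$ which agrees with $\cA$ off $E$. Then $K_{\cA'}=\rho^*K_{\cA}+aE$, where
\begin{equation}\label{eqn.a}
a=1+\Delta_E-\mult_z\Delta .
\end{equation}

\begin{prop}\label{prop.blowup}
Suppose $P$ is regular at $z$. Let $P'$ be its strict transform, and let $z'$ be the point of $P'\cap E$. Then
$$
\lambda_{z'}(P')=\lambda_z(P)+a-\frac1e .
$$
\end{prop}

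\begin{proof}
We identify $\cO_{P',z'}$ with $\cO_{P,z}$, and we use primes for the lattices defined by $\cA'$. Duality reverses relative lengths, so
$$
\ell_n(z')-\ell_n(z)=-[G'_n:G_n]-[G'_{-n}:G_{-n}].
$$
Put $x=[\cA':\rho^*\cA]$, computed at the generic point of $E$. Comparing discriminants gives $2x=d^2(\mult_z\Delta-\Delta_E)=d^2(1-a)$. Since $\rho^*P=P'+E$, the relative length of $\cJ_{P'}^{1-e}$ and $\rho^*\cJ_P^{1-e}$ at $E$ is $x-d^2(1-1/e)$. Now restrict the determinants of these bundles to $P'$, which meets $E$ transversally. Relative length is additive in filtrations, so
$$
\sum_{n=0}^{e-1}[G'_n:G_n]=x, \qquad \sum_{n=0}^{e-1}[G'_{-n}:G_{-n}]=x-d^2\bigl(1-\tfrac1e\bigr).
$$
These two numbers add up to $d^2(1/e-a)$.
\end{proof}

\section{Terminal resolutions}\label{section.terminal}

We continue to let $\cA$ be a normal order on a geometric surface. In this section, whenever we blow up a point $z$, we extend the order by a maximal order at the exceptional curve. We write $a(z)$ for the number (\ref{eqn.a}), and we call $z$ \emph{terminal} if $a(z)>0$. By Lemma \ref{lemma.ef}, $a(z)\in\frac1d\mathbb{Z}$. We keep the same letter for a curve and its strict transforms.

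\begin{lemma}\label{lemma.monotone}
Let $E$ be the exceptional curve over $z$. Then
\begin{equation}\label{eqn.total}
\sum_{z'\in E}\lambda_{z'}(E)=\frac{1-2g}{e_E}-a(z).
\end{equation}
Let $z'\in E$, and let $z''$ be the point of $E$ above $z'$ on the blowup of $z'$. Then
$$
0\leq\lambda_{z''}(E)\leq a(z')-a(z).
$$
In particular $a(z)\leq a(z')\leq 1$, and every point infinitely near to a terminal point is terminal.
\end{lemma}

\begin{proof}
We have $K_{\cA'}\cdot E=-a(z)$, $E^2=-1$ and $f=e_E$, so (\ref{eqn.total}) is Proposition \ref{prop.adjunction}. It shows that $a(z)\leq 1$ and that $\lambda_{z'}(E)\leq 1/e_E-a(z)$. Now apply Proposition \ref{prop.blowup} at $z'$.
\end{proof}

A \emph{chain} is an infinite sequence of closed points $z_i\in Z_i$, where $Z_0=Z$, the surface $Z_{i+1}$ is the blowup of $z_i$, and $z_{i+1}$ lies on the exceptional curve $E_i\subset Z_{i+1}$.

\begin{prop}\label{prop.chain}
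Along any chain, $a(z_i)$ is eventually equal to a constant $a$, and the following hold.
\begin{enumerate}
\item If $i$ is large and $z_{i+1}$ lies on $E_{i-1}$, then $a\geq 1/e_{E_{i-1}}$.
\item If a curve $P\subset Z_j$ is regular at $z_j$ and passes through $z_i$ for all $i\geq j$, then $a\geq 1/e_P$.
\item We have $a>0$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lemma.monotone}, the sequence $a(z_i)$ is nondecreasing and bounded. It lies in $\frac1d\mathbb{Z}$, so it is eventually constant.

In (1), Lemma \ref{lemma.monotone} gives $\lambda_{z_{i+1}}(E_{i-1})=0$. After one more blowup this defect becomes $a-1/e_{E_{i-1}}$, which must be nonnegative. In (2), every blowup from some stage on changes the defect of $P$ by $a-1/e_P$, and the defect stays nonnegative.

We now prove (3). By (1), we may assume that for some $j\geq1$ we have $z_{i+1}\notin E_{i-1}$ for all $i\geq j$. Replace $Z_j$ by $\Spec R$, where $R$ is the completed local ring at $z_j$. The order remains normal. The completions at the later exceptional curves do not change, so neither do the numbers $a(z_i)$. Choose parameters $x,y$ of $R$ such that $x$ defines $E_{j-1}$. By induction on $n$, there exist $b_1,b_2,\ldots\in R$ such that
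$$
x \quad\text{and}\quad x^{-n}(y-b_1x-\cdots-b_nx^n)
$$
are parameters at $z_{j+n}$, with $x$ defining $E_{j+n-1}$. The regular curve $y=\sum_n b_nx^n$ passes through all these points, and (2) applies.
\end{proof}

\begin{cor}\label{cor.terminal}
After finitely many blowups of non-terminal points, all points are terminal.
\end{cor}

\begin{proof}
A point outside the support of $\Delta$ is terminal by (\ref{eqn.a}). If $z$ is a regular point of a curve $P$ with $\lambda_z(P)=0$, then $a(z)\geq 1/e_P$ by Proposition \ref{prop.blowup}. Thus there are only finitely many non-terminal points. Blow them all up, and repeat. If this never stopped, K\"onig's lemma would give a chain of non-terminal points, contrary to Proposition \ref{prop.chain}(3).
\end{proof}

\section{Resolution of singularities}

In this section we show that a small defect implies regularity. We apply this first to terminal points, and then to arbitrary surfaces.

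\subsection{A criterion for regularity}

\begin{prop}\label{prop.criterion}
Let $\cA$ be a normal order on a geometric surface, and let $z$ be a point of a proper curve $P$. Suppose that $\cJ_P$ and $\cA^{\#}$ are generated at $z$ by normalizing elements, and that $\lambda_z(P)<1/f$. Then the completion $\Lambda$ of $\cA/\cJ_P$ at $z$ is hereditary, with principal radical. Furthermore, both $\cA$ and $P$ are regular at $z$.
\end{prop}

\begin{proof}
We complete everything at $z$. Let $R$ be the local ring of $Z$, let $\pi$ generate $\cJ_P$, and let $S=\prod_y\widehat{\cO}_{C,y}$, where $y$ runs over the points of $C$ above $z$. Choose a nonzero nonunit $u\in\cO_{P,z}$ and put $O=k[[u]]$. Since $S$ is a product of discrete valuation rings, $\Hom_O(S,O)$ is generated over $S$ by a single element $\tau$. We identify $\Lambda^{\vee}=\Hom_O(\Lambda,O)$ with the lattice dual to $\Lambda$ under the form $\tau\tr$. The dual of $H_0$ under this form is $H_0^*$, so that
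$$
\Lambda\subset H_0\subset H_0^*\subset\Lambda^{\vee} \qquad\text{and}\qquad \len(\Lambda^{\vee}/\Lambda)=\ell_0(z).
$$

\medskip\noindent
{\it Step 1: We have $\Lambda^{\vee}=w^{-1}\Lambda$, where $w\in\Lambda$ normalizes $\Lambda$.}
By local duality,
$$
\Lambda^{\vee}\cong\operatorname{Ext}^1_R(\Lambda,R)\cong\cA^{\#}\pi^{-1}/\cA^{\#},
$$
and this is a free right $\Lambda$-module of rank one. Hence $\Lambda^{\vee}=w^{-1}\Lambda$, and $w\in\Lambda$ because $1\in\Lambda^{\vee}$. As $\Lambda^{\vee}$ is a bimodule, $w\Lambda w^{-1}\subset\Lambda$. Conjugation has determinant one, so equality holds.

\medskip\noindent
{\it Step 2: We have $\ord_y\det w<r$ for every $y$.}
Since $G_n=\Lambda\pi^n$, all the numbers $\ell_n(z)$ are equal. Thus $\lambda_z(P)=\ell_0(z)/er^2$, and the hypothesis says that
$$
r\sum_y\ord_y\det w=\len(\Lambda/w\Lambda)=\ell_0(z)<cr^2 .
$$
Conjugation by $\pi$ preserves $\Lambda$ and changes $\tau$ by a unit of $S$. It therefore multiplies $\Lambda^{\vee}$ by a unit of $S$, so the nonnegative integers $\ord_y\det w$ are constant on $\sigma$-orbits. Each orbit has at least $c$ elements, and the claim follows.

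\medskip\noindent
{\it Step 3: The radical $\mathfrak{r}$ of $\Lambda$ is principal.}
Let $\varpi$ generate the radical of $S$, and put $\theta=\varpi w^{-1}$. The elements of $\mathfrak{r}$ are topologically nilpotent, so $\tr(\mathfrak{r})\subset\varpi S$. Hence $\varpi^{-1}\mathfrak{r}\subset\Lambda^{\vee}$. It follows that $I=\theta^{-1}\mathfrak{r}$ is a two-sided ideal of $\Lambda$, stable under conjugation by $\theta$. We show that $I=\Lambda$.

Choose an idempotent $\epsilon\in\Lambda$ such that the image of $1-\epsilon$ in $\Lambda/\mathfrak{r}$ is the central idempotent generating the image of $I$. Then $\theta\epsilon\theta^{-1}$ and $\epsilon$ agree modulo $\mathfrak{r}$, so they are conjugate in $\Lambda$. After multiplying $\theta$ on the left by a unit, we may assume that it commutes with $\epsilon$. Since $\epsilon I\subset\mathfrak{r}$, we get
$$
\epsilon I\subset\epsilon\mathfrak{r}=\theta\epsilon I .
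$$
As $\theta$ normalizes a lattice, its eigenvalues at a given $y$ all have the same valuation. This valuation is positive by Step 2, so $\theta^n\rightarrow0$. Therefore $\epsilon I=0$. Since $I$ is a full lattice, $\epsilon=0$ and $I=\Lambda$.

Thus $\mathfrak{r}=\theta\Lambda$ is projective and $\Lambda$ is hereditary. By \cite[7.3.7]{mr}, $\cA$ is regular at $z$.

\medskip\noindent
{\it Step 4: The curve $P$ is regular at $z$.}
The order $\Lambda$ is a product of block triangular matrix orders over the factors of $S$. It therefore contains an element $\overline{s}$ with $\sum_y\ord_y\det\overline{s}=1$. Lift it to $s\in\cA$. Left multiplication by $s$ is injective on each $G_n$, with cokernel of length $r$. Its cokernel on $\cA|_P$ thus has length $er=d$. Its determinant on this free $\cO_P$-module is $\operatorname{Nrd}(s)^d$. By \cite[Lemma A.2.6 and Example A.2.3]{fulton}, the module $\cO_P/(\operatorname{Nrd}(s))$ has length one. Hence the maximal ideal of $\cO_P$ is principal.
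\end{proof}

\subsection{Terminal points}

\begin{thm}\label{thm.regular}
A normal order on a geometric surface is regular at every terminal point.
\end{thm}

\begin{proof}
Let $z$ be terminal for $\cA$, and let $\cA'$ be an extension to the blowup which is maximal at $E$. Put $\cB=(\cA')^{\natural}$, and base change to the completed local ring at $z$. Let $U$ be the punctured spectrum of this ring. We write $e=e_E$, $\cJ=\cJ_E\subset\cB$ and $\Lambda=\cB/\cJ$.

\medskip\noindent
{\it Step 1: We describe the torsion-free $\Lambda$-modules.}
Formula (\ref{eqn.total}) holds for $\cB$. It gives $g=0$ and $\sum\lambda_{z'}(E)<1/e$. By Lemma \ref{lemma.natural} and Proposition \ref{prop.criterion}, $\Lambda$ is a hereditary order in $M_r(k(C))$ on $C\cong\mathbb{P}^1$. At each $y\in C$ it has blocks of equal size, say $n_y$ of them. Such a point contributes $r^2(1-1/n_y)$ to $\ell_0$. Hence $\sum_y(1-1/n_y)=1-ea(z)<1$. It follows that at most one $n_y$ exceeds $1$, and that the largest, $n$, satisfies
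\begin{equation}\label{eqn.n}
a(z)=1/ne .
\end{equation}
Thus the $\Lambda$-modules are the sheaves on a weighted projective line with the single weight $n$. By Grothendieck's splitting theorem for these lines \cite{gl}, every torsion-free coherent module is a direct sum of rank one modules $\cL_j$, $j\in\mathbb{Z}$, and
\begin{equation}\label{eqn.hom}
\sHom_{\Lambda}(\cL_i,\cL_j)\cong\cO_C(\lfloor(j-i)/n\rfloor).
\end{equation}
Since $\Hom(\cL_i,\cL_j)\neq0$ exactly when $i\leq j$, an autoequivalence acts on the indices by a translation. Let $T$ be the autoequivalence $-\otimes_{\Lambda}\cJ/\cJ^2$. Then $T^e$ is the twist by $\cO_E(1)$, which has degree $e$ on $C$. Therefore $T\cL_j\cong\cL_{j+n}$.

If $\cM$ is a reflexive $\cB$-module, then $\overline{\cM}=\cM/\cM\cJ$ is torsion-free, hence locally projective over $\Lambda$. It follows that $\cM$ is locally projective. We call $\cM$ \emph{balanced} if every summand $\cL_j$ of $\overline{\cM}$ has $0\leq j<n$.

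\medskip\noindent
{\it Step 2: Every reflexive $\cB|_U$-module has a balanced extension.}
Take any reflexive extension $\cM$. After twisting by a power of $\cJ$, we may assume that all indices are less than $n$. If $\overline{\cM}=\cL_j\oplus\mathcal{F}$ with $j<0$, let $\cM'$ be the kernel of $\cM\rightarrow\cL_j$. There is an exact sequence
$$
0\rightarrow\cL_{j+n}\rightarrow\overline{\cM'}\rightarrow\mathcal{F}\rightarrow0 .
$$
By (\ref{eqn.hom}), all indices of $\cM'$ are less than $n$. Their sum has increased by $n$, because $\sum_{i=0}^{n-1}\chi(\cL_i,\cL_j)=j+1$. The process must therefore stop, and it stops at a balanced module.

\medskip\noindent
{\it Step 3: If $\cM$ and $\cM'$ are balanced, every map $\overline{\cM}\rightarrow\overline{\cM'}$ lifts to a map $\cM\rightarrow\cM'$.}
By (\ref{eqn.hom}), $H^1(\sHom(\overline{\cM},T^l\overline{\cM'}))=0$ for $l\geq1$. The theorem on formal functions gives $H^1(\sHom(\cM,\cM'\cJ))=0$, as required.

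\medskip\noindent
{\it Step 4: We complete the proof.}
The orders $\cA$ and $\cB$ are Morita equivalent on $U$. Let $\cM_0$ be a balanced extension of the $\cB|_U$-module corresponding to $\cA|_U$. We claim that each of $\cL_0,\ldots,\cL_{n-1}$ occurs in $\overline{\cM_0}$.

Let $\cM$ be either $\cM_0$ or $\cB$. Suppose $\overline{\cM}$ has $\mu$ summands, of which $\mu_j$ have index congruent to $j$ modulo $n$. The order $\sEnd_{\cB}(\cM)$ has rank $e^2\mu^2$. Its restriction to $E$ is filtered by the sheaves $\sHom(\overline{\cM},T^l\overline{\cM})$ for $0\leq l<e$. Thus (\ref{eqn.hom}) gives
$$
\frac{\chi(\sEnd_{\cB}(\cM)|_E)}{e^2\mu^2}=\frac12+\frac{1}{2e}\sum_{j=0}^{n-1}\Bigl(\frac{\mu_j}{\mu}\Bigr)^2 .
$$
For both choices of $\cM$, this order is normal and has the same divisor $\Delta$ as $\cA'$. By (\ref{eqn.chern}), the left-hand side equals $1-\Delta\cdot E/2$ in both cases. For $\cM=\cB$ the $\mu_j$ are all equal, since the blocks of $\Lambda$ have equal size. Hence $\sum_j(\mu_j/\mu)^2=1/n$ for $\cM_0$ as well. This forces its $\mu_j$ to be equal, which proves the claim.

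Now let $\cM$ be any balanced module. Then $\overline{\cM}$ is a summand of a power of $\overline{\cM_0}$. By Step 3 and Nakayama's lemma, $\cM$ is a summand of a power of $\cM_0$. Taking sections over $U$ and using Step 2, we find that every finitely generated reflexive module over the completion of $\cA_z$ is projective. Second syzygies are reflexive, so the theorem follows.
\end{proof}

The proof gives some numerical information which we will need in Section \ref{section.classification}.

\begin{cor}\label{cor.numerics}
Let $\cA$ be a maximal order on a projective geometric surface, and let $P$ be a curve.
\begin{enumerate}
\item If $z$ is a terminal point at which $P$ is regular, then $1/a(z)$ is an integer divisible by $e_P$. If it equals $e_P$, then $\lambda_z(P)=0$ for the order $\cA^{\natural}$, and the points of $C$ above $z$ form one $\sigma$-orbit, of size $e_P/e_E$. This case occurs at a general point of $P$.
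\item We have $\Delta_P=\sum_{i\geq0}(1-1/e_i)$, where $e_0=e_P$ and $e_{i+1}$ divides $e_i$. Here $e_1$ is the index of the exceptional curve over a general point of $P$.
\end{enumerate}
\end{cor}

\begin{proof}
We keep the notation of the last proof, except that $C$ and $\sigma$ now refer to $P$. Twisting by the invertible ideal $\cJ_P\subset\cB$ is an autoequivalence of $\Lambda$-modules whose $e_P$th power is the twist by $\cO_E(-1)$. It therefore translates indices by $-ne/e_P$. This must be an integer, and (\ref{eqn.n}) gives the first assertion.

Suppose $e_P=ne$. Then the modules $\cL_j/\cL_j\cJ_P\cong\cL_j/\cL_{j-1}$ are simple. Hence $\cB/(\cJ_E+\cJ_P)$ is semisimple, with $n$ simple modules. Twisting by $\cJ_E$ fixes these modules, and twisting by $\cJ_P$ permutes them cyclically. At the point $P\cap E$, the radical of $\cB/\cJ_P$ is thus generated by $\cJ_E$, so this order is hereditary. The radical of a hereditary order permutes cyclically the simple modules over each point of $C$. So there is just one simple module over each point. It follows that $\cB/\cJ_P$ is maximal, and that there are $n$ points, permuted cyclically by $\sigma$. The defect at $P\cap E$ therefore vanishes. Since $\cB$ is a matrix ring over $\cA^{\natural}$ off $E$, Proposition \ref{prop.blowup} gives $\lambda_z(P)=0$.

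At a general point of $P$ we have $a(z)\geq1/e_P$, as in the proof of Corollary \ref{cor.terminal}. Hence equality holds, which completes (1). At such a point (\ref{eqn.a}) reads $\Delta_P=(1-1/e_P)+\Delta_E$. We obtain (2) by iteration, noting that $\Delta_P=0$ when $e_P=1$ by Lemma \ref{lemma.ef}.
\end{proof}

\subsection{The resolution theorem}
We now let $Z$ be an arbitrary surface. A maximal order stays normal when the residue fields are closed up, but it need not stay maximal. We will compare it with an order to which Section \ref{section.terminal} applies.

\begin{thm}\label{thm.resolution}
There exist a finite sequence of blowups of closed points $Z'\rightarrow Z$ and a maximal order $\cA'$ in $D$ on $Z'$ such that the maximal order $(\cA')^{\natural}\subset M_N(D)$ is regular at every closed point.
\end{thm}

\begin{proof}
Choose a maximal order $\cA$ on $Z$. Call a closed point \emph{bad} if $\cA^{\natural}$ is not regular there. This depends only on the stalk of $\cA$, and there are finitely many bad points by Lemma \ref{lemma.natural}. Blow them up, extend $\cA$ to a maximal order, and repeat. Suppose that this never stops. By K\"onig's lemma, there is a chain of bad points $z_i\in Z_i$ for maximal orders $\cA_i$.

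\medskip\noindent
{\it Step 1: We pass to geometric surfaces.}
Let $R$ be the completion of the strict henselization of $\cO_{Z,z_0}$. Its residue field is algebraically closed, and $\cO_{Z,z_0}\rightarrow R$ is regular by excellence. We lift the chain to a chain over $\Spec R$, and keep the same notation for it. The induced homomorphisms of local rings at the points $z_i$ are regular. Hence $\cA_i^{\natural}$ pulls back to a normal order $\cA_i^+$ over the new local ring at $z_i$. Its dual and its ideal $\cJ_{E_{i-1}}$ are generated by normalizing elements. Since regularity descends, $\cA_i^+$ is not regular.

Let $\cB_0$ be the pullback of $\cA$ to $R$. Let $\cB_i$ be its successive extensions by orders which are maximal at the exceptional curves. From now on, the symbols $e_P$ and $a(z_i)$ refer to the orders $\cB_i$.

\medskip\noindent
{\it Step 2: We choose a point of the chain.}
Consider the total transform of the closed point together with the curves at which $\cB_0$ is not Azumaya. We call it the \emph{boundary}. By embedded resolution of curves and Proposition \ref{prop.chain}, for all large $i$ the boundary has simple normal crossings at $z_i$, and $a(z_i)=a>0$. We claim that for some large $i$, one of the following holds:
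\begin{enumerate}
\item[(a)] $E_i$ is the only boundary curve through $z_{i+1}$;
\item[(b)] there is exactly one other such curve $P$, and $a\geq1/e_P$.
\end{enumerate}
If (a) fails for all large $i$, let $P_i$ be the other boundary curve through $z_{i+1}$. It passes through $z_i$, so it equals $E_{i-1}$ or $P_{i-1}$. If the first case occurs for some large $i$, apply Proposition \ref{prop.chain}(1). Otherwise $P_i$ is eventually independent of $i$, and we apply Proposition \ref{prop.chain}(2).

\medskip\noindent
{\it Step 3: We show that $\cA_{i+1}^+$ is regular.}
Put $E=E_i$. Let $\cC$ be the normal order on $Z_{i+1}$ which agrees with $\cA_{i+1}^+$ at the curves through $z_{i+1}$, and with $M_N(\cB_{i+1})$ at all other curves. Write $e'$ for its indices. The integer $f$ attached to $E$ is the same for $\cC$ and $\cB_{i+1}$, and it equals $e_E$. By (\ref{eqn.invariant}), in case (b) we have
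$$
\Bigl(K_{\cC}+\frac{1}{e'_E}E\Bigr)\cdot E=-a-\frac1f+\Bigl(\frac1{e_P}-\frac1{e'_P}\Bigr)<-\frac1f .
$$
In case (a) the term in parentheses on the right is absent, and the inequality again holds. By Proposition \ref{prop.adjunction}, the sum of the defects of $\cC$ along $E$ is less than $1/f$. The stalk of $\cC$ at $z_{i+1}$ is $\cA_{i+1}^+$, which is therefore regular by Proposition \ref{prop.criterion}. This contradicts Step 1.
\end{proof}

\section{Birational classification}\label{section.classification}

In this section $Z$ is projective over an algebraically closed field $k$, and $\cA$ is maximal. We write $K=K_{\cA}$. This is the divisor $K_D$ of the introduction.

\subsection{Minimal models}

\begin{prop}\label{prop.castelnuovo}
If $K\cdot P<0$ and $P^2<0$, then $P$ is a smooth rational curve with $P^2=-1$, and it contracts to a terminal point.
\end{prop}

\begin{proof}
Proposition \ref{prop.adjunction}, applied to $\cA^{\natural}$, reads
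$$
eK\cdot P+P^2=2g-2+e\sum_z\lambda_z(P).
$$
The left-hand side is less than $P^2\leq-1$. Hence $P^2=-1$, $g=0$ and $\sum_z\lambda_z(P)<1/e$. By Proposition \ref{prop.criterion}, $P$ is smooth. It is rational because $C$ is. Thus $P$ contracts to a smooth point $z$, and $a(z)=-K\cdot P>0$.
\end{proof}

\begin{prop}\label{prop.mmp}
The algebra $D$ has a terminal model $Z$ satisfying one of the following:
\begin{enumerate}
\item $K$ is nef;
\item $Z$ is a $\mathbb{P}^1$-bundle over a curve, and $K\cdot F<0$ for a fiber $F$;
\item $Z=\mathbb{P}^2$ and $-K$ is ample.
\end{enumerate}
In the first case, the birational map from any terminal model to $Z$ is a morphism.
\end{prop}

\begin{proof}
By Corollary \ref{cor.terminal} and Proposition \ref{prop.castelnuovo}, there is a terminal model containing no curve with $K\cdot P<0$ and $P^2<0$. Suppose $K$ is not nef. Then it is negative on some extremal ray $R$ of the closed cone of curves. If $R\cdot P<0$ for a curve $P$, then $R$ is spanned by $P$, which we have excluded. Hence $R$ is nef, and $K_Z\cdot R\leq K\cdot R<0$. Mori's classification of $K_Z$-negative extremal rays on a smooth surface \cite[Theorems 1.24 and 1.28]{km} now gives (2) or (3).

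Suppose $K$ is nef, and let $Y$ be another terminal model. Resolve $Y\dashrightarrow Z$ by a shortest sequence of blowups $W\rightarrow Y$. If $W\neq Y$, the last exceptional curve $E$ is not contracted by $W\rightarrow Z$. Let $K'$ be the canonical divisor of $D$ on $W$. By Lemma \ref{lemma.monotone} applied over $Y$, we have $K'\cdot E<0$. By the same lemma applied over $Z$, the divisor $K'$ is the pullback of $K$ plus an effective exceptional divisor. Hence $K'\cdot E\geq0$, a contradiction.
\end{proof}

Blowing up a terminal point adds an effective exceptional divisor to $K$. Any two terminal models have a common iterated blowup, so they have the same plurigenera.

\subsection{Nonvanishing}

\begin{prop}\label{prop.nonvanishing}
If $K$ is nef, then $h^0(Z,mK)\neq0$ for some $m>0$ divisible by $d$.
\end{prop}

\begin{proof}
Suppose not. Then $K^2=0$, and $Z$ is birationally ruled by Enriques' theorem. In particular $h^2(mK)=h^0(K_Z-mK)=0$. By Riemann--Roch,
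$$
0\geq\chi(mK)=\chi(\cO_Z)+\tfrac{m}{2}K\cdot\Delta .
$$
Hence $K\cdot\Delta=0$, and the ruling $Z\rightarrow B$ has a base of positive genus. Let $\Delta_h$ be the horizontal part of $\Delta$, and let $F$ be a fiber.

First suppose that the coefficients of $\Delta_h$ are at most $1$. By \cite{fujino} and \cite{tanaka}, the $(K_Z+\Delta_h)$-minimal model program contracts only rational curves. It ends either with a Mori fiber space or with a model on which $K_Z+\Delta_h$ is semiample. All rational curves are vertical, so the program takes place over $B$, and a Mori fibration would be the given ruling. But $(K_Z+\Delta_h)\cdot F=K\cdot F\geq0$. Hence a multiple of $K_Z+\Delta_h\leq K$ has a section, a contradiction.

So there is a horizontal curve $P$ with $\Delta_P>1$. We have $K\cdot P=0$ and $g\geq1$, so $P^2\geq0$ by Proposition \ref{prop.adjunction}. On the other hand,
$$
0\leq 2p_a(P)-2=(1-\Delta_P)P^2-(\Delta-\Delta_PP)\cdot P\leq0 .
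$$
Thus $P$ is a smooth elliptic curve with $P^2=0$, disjoint from the rest of $\Delta$. By Proposition \ref{prop.adjunction} again, $g=1$ and all defects vanish. This means that $G_n=H_{-n}^*$ and $G_{-n}=H_{-n}$ for $0\leq n<e$. Since $\omega_C$ and $\omega_P$ are trivial, $G_n$ and $G_{-n}$ are dual bundles on $P$. Taking determinants in the filtrations used to prove Proposition \ref{prop.adjunction}, we find that $d^2(\Delta_P-1+1/e)P$ is trivial on $P$. Hence $P|_P$ and $K|_P\sim_{\mathbb{Q}}(\Delta_P-1)P|_P$ are torsion.

By the Hodge index theorem, $K\equiv bP$ for some rational $b\geq0$. The difference $K-bP$ is pulled back from $\operatorname{Pic}^0(B)\otimes\mathbb{Q}$, and its restriction to $P$ is torsion. Therefore $K\sim_{\mathbb{Q}}bP$, which is again a contradiction.
\end{proof}

\subsection{Noncommutative projective lines}

\begin{prop}\label{prop.plane}
In case (3) of Proposition \ref{prop.mmp}, suppose that some index $e_P$ is at least $42$. Then the blowup of a suitable point is in case (2).
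\end{prop}

\begin{proof}
Choose $P$ with $e=e_P$ as large as possible, and put $\varepsilon=3-\deg\Delta>0$. On the blowup of a point $z$ we have $K\cdot F=a(z)-\varepsilon$. We may therefore assume that $a(z)\geq\varepsilon$ for all $z$, and seek a contradiction. Taking a general point of $P$ gives $\varepsilon\leq1/e$.

Use Corollary \ref{cor.numerics}(2) to write $\deg\Delta$ as a sum of terms of the form $1-1/n$, repeating the terms of each curve according to its degree. Remove one term $1-1/e$ belonging to $P$. The remaining terms add up to $2-\varepsilon+1/e$, which lies in $[2,2+\frac1{42})$. A sum of such terms which exceeds $2$ is at least $2+\frac1{42}$. Hence the sum equals $2$. It follows that $\varepsilon=1/e$, and that the remaining denominators are $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. In particular $P$ is a line, and the integer $e_1$ attached to it is at most $6$.

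By Corollary \ref{cor.numerics}(1), we have $a(z)\leq1/e$ at every point of $P$, so equality holds. Hence all defects of $\cA^{\natural}$ along $P$ vanish, and $\sigma$ is transitive on every fiber of $C\rightarrow P$. Since $(K+P/e)\cdot P=0$, Proposition \ref{prop.adjunction} gives $g=1$. The curve $C/\langle\sigma\rangle$ maps bijectively to $P$, so it is rational. Thus $\sigma$ is not a translation. It therefore has a fixed point, and its order is at most $6$. But a general orbit has $e/e_1\geq7$ elements.
\end{proof}

\begin{thm}\label{thm.classify}
Suppose $D$ is a division algebra.
\begin{enumerate}
\item If some plurigenus is nonzero, then $D$ has a unique terminal model on which $K$ is nef, and every terminal model is an iterated blowup of it.
\item If all plurigenera vanish, then either $D$ is the function field of a noncommutative projective line over the function field of a curve, or $\mathbb{P}^2$ is a terminal model with $-K$ ample and all $e_P\leq41$. In the latter case the period of $D$ divides $\operatorname{lcm}(1,\ldots,41)$.
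\end{enumerate}
\end{thm}

\begin{proof}
The plurigenera vanish in cases (2) and (3) of Proposition \ref{prop.mmp}. By Proposition \ref{prop.nonvanishing}, they do not all vanish in case (1). This proves the first assertion. By Proposition \ref{prop.plane}, two situations remain.

Suppose first that $Z\rightarrow B$ is a $\mathbb{P}^1$-bundle with $K\cdot F<0$. Let $\cA_{\eta}$ be the restriction of $\cA$ to the generic fiber. By (\ref{eqn.chern}), its Euler characteristic over $k(B)$ is $-d^2K\cdot F/2>0$. Now $H^0(\cA_{\eta})$ is a division ring, and $H^1(\cA_{\eta})$ is a vector space over it. Hence $H^1(\cA_{\eta})=0$. This says that the coherent $\cA_{\eta}$-modules form a homogeneous noncommutative curve of genus zero, with function field $D$ \cite{kussin}, \cite{kussin2}. By \cite{witt}, every such curve is equivalent to $\mathbb{P}(V)$, where $V$ is a bimodule of dimensions $(2,2)$ or $(1,4)$ over two finite-dimensional division $k(B)$-algebras. These algebras are fields by Tsen's theorem.

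Finally, suppose that $Z=\mathbb{P}^2$ and that all $e_P\leq41$. Put $M=\operatorname{lcm}(1,\ldots,41)$. By the proof of Lemma \ref{lemma.ef}, $e_P$ is the index of the completion of $D$ at $P$. Thus $M[D]$ is unramified at every curve. By purity it lies in $\operatorname{Br}(\mathbb{P}^2)=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{artinlipman} M. Artin, \emph{Lipman's proof of resolution of singularities for surfaces}, in Arithmetic Geometry, Springer, 1986.

\bibitem{artin} M. Artin, \emph{Some problems on three-dimensional graded domains}, in Representation Theory and Algebraic Geometry, London Math. Soc. Lecture Note Ser. 238, 1997.

\bibitem{adj} M. Artin and A. J. de Jong, \emph{Stable orders over surfaces}, manuscript, 2004.

\bibitem{ci} D. Chan and C. Ingalls, \emph{The minimal model program for orders over surfaces}, Invent. Math. 161 (2005).

\bibitem{ciarith} D. Chan and C. Ingalls, \emph{The minimal model program for arithmetic surfaces enriched by a Brauer class}, arXiv preprint.

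\bibitem{citerminal} D. Chan and C. Ingalls, \emph{Terminal orders on arithmetic surfaces}, arXiv preprint.

\bibitem{ck} D. Chan and R. Kulkarni, \emph{Del Pezzo orders on projective surfaces}, Adv. Math. 173 (2003).

\bibitem{fujino} O. Fujino, \emph{Minimal model theory for log surfaces}, Publ. Res. Inst. Math. Sci. 48 (2012).

\bibitem{fulton} W. Fulton, \emph{Intersection Theory}, 2nd ed., Springer, 1998.

\bibitem{gl} W. Geigle and H. Lenzing, \emph{A class of weighted projective curves arising in representation theory of finite dimensional algebras}, Lecture Notes in Math. 1273, Springer, 1987.

\bibitem{kato} K. Kato, \emph{Class field theory, $\mathcal{D}$-modules, and ramification on higher dimensional schemes, I}, Amer. J. Math. 116 (1994).

\bibitem{km} J. Koll\'ar and S. Mori, \emph{Birational Geometry of Algebraic Varieties}, Cambridge Univ. Press, 1998.

\bibitem{kussin} D. Kussin, \emph{Noncommutative curves of genus zero: related to finite dimensional algebras}, Mem. Amer. Math. Soc. 201 (2009).

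\bibitem{kussin2} D. Kussin, \emph{Weighted noncommutative regular projective curves}, J. Noncommut. Geom. 10 (2016).

\bibitem{langton} S. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).

\bibitem{lipman} J. Lipman, \emph{Desingularization of two-dimensional schemes}, Ann. of Math. 107 (1978).

\bibitem{mr} J. C. McConnell and J. C. Robson, \emph{Noncommutative Noetherian Rings}, Grad. Stud. Math. 30, Amer. Math. Soc., 2001.

\bibitem{nyman} A. Nyman, \emph{The geometry of arithmetic noncommutative projective lines}, J. Algebra 414 (2014).

\bibitem{witt} A. Nyman, \emph{Witt's theorem for noncommutative conics}, Appl. Categ. Structures 25 (2017).

\bibitem{rains} E. M. Rains, \emph{The birational geometry of noncommutative surfaces}, arXiv:1907.11301.

\bibitem{reiner} I. Reiner, \emph{Maximal Orders}, Academic Press, 1975.

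\bibitem{rvdb} I. Reiten and M. Van den Bergh, \emph{Two-dimensional tame and maximal orders of finite representation type}, Mem. Amer. Math. Soc. 80 (1989).

\bibitem{tanaka} H. Tanaka, \emph{Minimal models and abundance for positive characteristic log surfaces}, Nagoya Math. J. 216 (2014).

\bibitem{vdb} M. Van den Bergh, \emph{Non-commutative $\mathbb{P}^1$-bundles over commutative schemes}, Trans. Amer. Math. Soc. 364 (2012).

\end{thebibliography}

\end{document}
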